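\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{algorithm}{Algorithm}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\ellb}{\boldsymbol{\ell}}

\begin{document}
\title{A Construction of Substitutions with a Lebesgue Component: Irrational Expansion and Odd Multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Rudin--Shapiro substitution is the standard example of a self-similar system whose spectrum has a Lebesgue component. In its known generalizations, the expansion factor is an integer and the multiplicity of the component is even. We show that neither restriction is necessary. Our tool is a complete complementary code (CCC) whose sequence sets have distinct lengths. We prove that a self-similar CCC always yields a Lebesgue component, derive two restrictions on such codes, and give three algorithms for constructing them. The smallest resulting example is a primitive substitution on 32 letters with expansion $2+\sqrt2$. More generally, every real quadratic or multiquadratic field is generated by the expansion of a substitution whose self-similar flow is weakly mixing and has a Lebesgue component. For infinitely many odd $N$, we also obtain a primitive substitution of constant length four whose Lebesgue component has multiplicity exactly $N$.
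\end{abstract}

\section{Introduction}
A primitive substitution generates a self-similar tiling of the line, which is reproduced when the tiles are stretched by an expansion factor $\theta$ and subdivided. Such tilings are basic models of aperiodic order, and irrational $\theta$ is the case relevant to quasicrystals \cite{BG}. Their discrete spectrum is well understood \cite{Qbook,Sol}, but much less is known about the type of their continuous spectrum \cite{BSsurvey}. In particular, a Lebesgue component, which corresponds to the diffuse diffraction of a random medium, has been found only in special circumstances.

The classical source of Lebesgue components is the complementary pair of Golay \cite{Golay}, which underlies the Rudin--Shapiro sequence. In sequence design, this pair was developed into the {\it complete complementary code} (CCC) by Suehiro and Hatori \cite{SH}. Han, Suehiro, and Hashimoto \cite{HSH} gave a general method for CCCs whose sequence sets have distinct lengths. They partition an orthogonal family into cells of equal length and energy, and connect the members of each cell by the rows of a unitary-like matrix chosen for that cell. Different cells can therefore grow at different rates.

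Lebesgue components of finite multiplicity go back to Mathew and Nadkarni \cite{MN} and Queff\'elec \cite{Q87}. Ageev \cite{Ageev} and Lema\'nczyk \cite{Lem} realized all even multiplicities by ergodic transformations. Guenais \cite{Guenais} reduced multiplicity one for Morse cocycles to the existence of flat polynomials; this route uses blocks of unbounded length and does not give a substitution. Further substitutions with a Lebesgue component were built from real and complex Hadamard matrices by Frank \cite{Frank}, Chan {\it et al.} \cite{CGS}, and Frank and Ma\~nibo \cite{FM}. All of these substitutions have constant length. In the opposite direction, Berlinkov and Solomyak \cite{BeS} found a necessary condition for an absolutely continuous component in the constant-length case. For general substitutions, Baake {\it et al.} \cite{BFGR,BGM} and Bufetov and Solomyak \cite{BS20,BS22} showed that absolute continuity forces a cocycle of Fourier matrices to have the largest possible Lyapunov exponent, and deduced singularity for many examples with irrational $\theta$. To our knowledge, the following two questions have remained open. Can a primitive substitution with irrational expansion have an absolutely continuous spectral component? Can a primitive substitution have a Lebesgue component of odd multiplicity?

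We answer both questions in the affirmative. From \cite{HSH} we take the cellwise connection of sequences of distinct lengths. The use of phases as part of the letters follows \cite{Q87,Frank,FM}, and the Fourier matrices are those of \cite{BGM,BS20}. Two ingredients are new. The first is a connection between cells whose energies have an irrational ratio, which is balanced by a Gauss sum. The second is a way to fill the gaps left by a weighing matrix of odd order, using a cell of shorter tiles.

Section II defines substitutions and self-similar CCCs. Section III relates these codes to the spectrum and gives two restrictions on them. Sections IV and V contain the constructions for irrational expansion and odd multiplicity, respectively. Their parameters are discussed in Section VI, and Section VII concludes. The longer proofs are in the appendices.

\subsection{Notations}
Vectors and matrices are written in bold, and ${\bf 1}$ is the all-one vector. The symbols $(\cdot)^\ast$, $(\cdot)^H$, and $\otimes$ stand for complex conjugation, Hermitian transposition, and the Kronecker product. We put $\omega_m=\exp(2\pi\mathrm{i}/m)$ and let $\Omega_m$ be the group of $m$th roots of unity. The Fourier transform matrix of order $m$ is ${\bf F}_m=[\omega_m^{-uv}]_{u,v=0}^{m-1}$ and, for $m$ a power of two, ${\bf H}_m$ is the Walsh--Hadamard matrix of order $m$.

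\section{Definitions}
A {\it substitution} $\zeta$ maps each letter of a finite alphabet to a nonempty word. Its matrix counts the letters in these words, and $\zeta$ is {\it primitive} if a power of the matrix is positive. The Perron--Frobenius eigenvalue $\theta$, always assumed to exceed one, is the {\it expansion}. Let $X$ be the set of two-sided sequences all of whose subwords occur in words $\zeta^n(a)$, and let $T$ be the shift on $X$. We call $\zeta$ {\it aperiodic} if $X$ is infinite. In the primitive case, $X$ has a unique invariant probability measure $\mu$, and the frequency of any word in $\zeta^n(a)$ converges to the measure of its cylinder, for every letter $a$ \cite{Qbook}. The {\it self-similar flow} is the suspension of $(X,T,\mu)$ in which the letters have positive lengths such that $\zeta(a)$ is $\theta$ times as long as $a$.

The shift or the flow has a {\it Lebesgue component of multiplicity at least $N$} if there are $N$ functions in $L^2$ with mutually orthogonal cyclic subspaces and with spectral measures equivalent to Lebesgue measure. The multiplicity is {\it exactly} $N$ if the spectrum on the orthogonal complement of these subspaces is singular. We use three known results on primitive aperiodic substitutions.
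\begin{itemize}
\item[(R1)] The self-similar flow is weakly mixing if and only if $\theta$ is not a Pisot number \cite{Sol}. Integers greater than one count as Pisot numbers.
\item[(R2)] If $\zeta$ has constant length $\theta$, then $\zeta^n$ is injective on $X$ and the sets $T^t\zeta^n(X)$, $0\le t<\theta^n$, partition $X$ \cite{Mosse}. Hence $\mu(\zeta^n(E))=\theta^{-n}\mu(E)$ for Borel sets $E$.
\item[(R3)] If $\zeta$ has constant length $\theta$ and its matrix has no eigenvalue of modulus $\sqrt\theta$, then the shift has singular spectrum \cite{BeS}.
\end{itemize}

Our letters have the form $\omega i$, where the {\it phase} $\omega$ lies in $\Omega_q$ and $i$ is one of $N$ {\it types}. A {\it family} $\mathcal S=\{{\bf s}^p\}$ assigns a nonempty word to each type $p$. It defines the substitution $\zeta(\omega p)=\omega{\bf s}^p$, where $\omega$ multiplies all phases of the word. The {\it type matrix} ${\bf M}$ has as its $(p,i)$ entry the number of letters of type $i$ in ${\bf s}^p$.

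Give type $i$ a length $\ell_i>0$ and an energy $e_i>0$. The position of a letter in a word is the total length of the preceding letters. For real $t$, let $s^p_i(t)=\omega$ if ${\bf s}^p$ has the letter $\omega i$ at position $t$, and let $s^p_i(t)=0$ if it has no letter of type $i$ there. Each word is thus a set of $N$ sequences. With the aperiodic correlation $R_{s,s'}(\tau)=\sum_t s(t)[s'(t+\tau)]^\ast$, we call $\mathcal S$ an {\it $({\bf e},\ellb)$-CCC} if
\begin{equation}
\sum_i e_iR_{s^p_i,s^{p'}_i}(\tau)=0\quad\text{unless $p=p'$ and $\tau=0$.}
\end{equation}
In terms of the {\it Fourier matrix} ${\bf B}(k)=\left[\sum_t s^p_i(t)\exp(2\pi\mathrm{i}kt)\right]_{p,i}$, this means
\begin{equation}
{\bf B}(k)\,\diag({\bf e})\,{\bf B}(k)^H=\diag({\bf Me})\quad\text{for all real }k.
\label{ccc}
\end{equation}
The property is unchanged if ${\bf e}$ or $\ellb$ is multiplied by a positive constant.

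\begin{example}
Partition the types into cells on which ${\bf e}$ and $\ellb$ are constant. For a cell of size $m$, list its types in a fixed order and take the phases from the $m$ rows of ${\bf F}_m$. The corresponding block of ${\bf B}(k)$ is ${\bf F}_m$ times a diagonal unitary matrix, so (\ref{ccc}) holds. This is the {\it connection} of \cite{HSH}. It multiplies the length and energy of the cell by $m$.
\end{example}

Let $\mathcal S\circ\mathcal V$ be the family obtained by applying the substitution of $\mathcal S$ to the words of $\mathcal V$. Its Fourier matrix for the lengths $\ellb$ is that of $\mathcal V$ for the lengths ${\bf M}\ellb$, multiplied on the right by that of $\mathcal S$ for $\ellb$. This gives the {\it composition rule}: if $\mathcal S$ is an $({\bf e},\ellb)$-CCC and $\mathcal V$ is an $({\bf Me},{\bf M}\ellb)$-CCC, then $\mathcal S\circ\mathcal V$ is an $({\bf e},\ellb)$-CCC.

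We call $\mathcal S$ a {\it self-similar CCC} with expansion $\theta>1$ if ${\bf M}$ is primitive, ${\bf Me}=\theta{\bf e}$, and $\mathcal S$ is an $({\bf e},{\bf e})$-CCC. A length vector $\ellb$ is then {\it admissible} if $\mathcal S$ is an $({\bf e},{\bf M}^n\ellb)$-CCC for all $n\ge0$. The vector ${\bf e}$ is always admissible.

\section{Self-similar complete complementary codes}
We first pass from codes to spectra and then identify two obstacles that a construction must avoid.

\subsection{The Lebesgue component}
For a sequence $x$ of letters, put $f_i(x)=\omega$ if $x_0=\omega i$, and $f_i(x)=0$ if $x_0$ has another type. Appendix I contains the proof of the next theorem.

\begin{theorem}
Let $\zeta$ be the substitution of a self-similar CCC with $N$ types and expansion $\theta$. Some power $\zeta^\rho$ restricts to a primitive substitution, with expansion $\theta^\rho$, on a set of letters in which all types occur. For every such restriction:
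\begin{enumerate}
\item the substitution is aperiodic, and its self-similar flow has a Lebesgue component of multiplicity at least $N$;
\item if ${\bf 1}$ is admissible, the functions $f_i\circ T^t$, for all types $i$ and integers $t$, are mutually orthogonal. Hence the shift also has a Lebesgue component of multiplicity at least $N$.
\end{enumerate}
\end{theorem}

\subsection{Two restrictions}
\begin{theorem}
Consider a self-similar CCC with $N$ types and phases in $\Omega_q$.
\begin{enumerate}
\item Its expansion belongs to $\mathbb Q(\omega_q)$. In particular, it is an integer if $q\in\{1,2,3,4,6\}$.
\item If $q=2$ and all energies are equal, then $N$ is even.
\end{enumerate}
\end{theorem}

The proof is in Appendix II. Thus an irrational expansion requires larger phase groups, and a binary code with an odd number of types requires distinct lengths.

\section{Irrational expansion}
\subsection{A generation algorithm}
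The smallest case can be checked by hand.

\begin{example}
Take types $a,b$ of energy $1$ and types $c,d$ of energy $\sqrt2$. With $\omega=\omega_8$, let
\begin{equation}
\begin{array}{rcrrrrl}
{\bf s}^a&=(&c&a&b&&)\\
{\bf s}^b&=(&&a&\omega^4b&d&)\\
{\bf s}^c&=(&\omega^5c&a&\omega^2b&\omega^3d&)\\
{\bf s}^d&=(&\omega^3c&a&\omega^6b&\omega^5d&).
\end{array}
\label{small}
\end{equation}
The words have energies $\theta,\theta,\sqrt2\theta,\sqrt2\theta$, where $\theta=2+\sqrt2$. Each type has its own column and each word occupies consecutive columns. Hence, whatever the lengths are, only the displayed alignment contributes to a correlation sum. The rows are orthogonal for the column weights $(\sqrt2,1,1,\sqrt2)$. This is clear for the first two rows, and the other pairs follow from
\begin{align*}
\sqrt2\,\omega^5+1+\omega^2&=0,\\
1-\omega^2+\sqrt2\,\omega^3&=0,\\
\sqrt2\,\omega^2+1-1+\sqrt2\,\omega^{-2}&=0
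\end{align*}
and their conjugates. So (\ref{small}) is a self-similar CCC for which every length vector is admissible.

The letter $a$ occurs in all four words, $c$ occurs in ${\bf s}^a$, and ${\bf s}^c$ contains $\omega^5c$ and all four types. Since $\omega^5$ generates $\Omega_8$, the substitution is primitive on all 32 letters. The same is true after connecting the cells $\{a,b\}$ and $\{c,d\}$ by ${\bf F}_2$, which gives the words $({\bf s}^a~{\pm{\bf s}^b})$ and $({\bf s}^c~{\pm{\bf s}^d})$. The expansion then becomes $4+2\sqrt2$, whose conjugate $4-2\sqrt2$ exceeds one.
\end{example}

Theorem 1 and (R1) now answer the first question of the introduction.

\begin{corollary}
There are primitive substitutions on 32 letters, with expansions $2+\sqrt2$ and $4+2\sqrt2$, whose shifts and self-similar flows have Lebesgue components. The second flow is weakly mixing.
\end{corollary}

In Example 2, the weight $\sqrt2$ is cancelled by the sum $1+\mathrm i$. For other square roots we use the classical chirp $c_m(u)=\exp(\pi\mathrm{i}u(u+m)/m)$. It has period $m$ and satisfies
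\begin{equation}
c_m(u+v)=c_m(u)c_m(v)\omega_m^{uv},\qquad
\sum_{u=0}^{m-1}c_m(u)=\omega_8^{1-m}\sqrt m .
\label{gauss}
\end{equation}
The second formula is the evaluation of a quadratic Gauss sum \cite[Ch.~1]{BEW}. Define the $m\times m$ matrices
\[
{\bf P}_m=\left[\omega_8^{m-1}c_m(u+w)\right]_{u,w},\qquad
{\bf Q}_m=\left[c_m(v)^\ast\omega_m^{-vw}\right]_{v,w}.
\]
Their entries are roots of unity. Both arise from ${\bf F}_m$ or its conjugate by scaling rows and columns by phases. Moreover, $c_m(u+w)c_m(v)\omega_m^{vw}=c_m(u+v+w)\omega_m^{-uv}$ by (\ref{gauss}). Therefore
\begin{equation}
{\bf P}_m{\bf P}_m^H={\bf Q}_m{\bf Q}_m^H=m{\bf I}_m,\qquad
{\bf P}_m{\bf Q}_m^H=\sqrt m\,{\bf F}_m .
\label{PQ}
\end{equation}

Given an integer $m\ge1$, put $L=m(m+1)$. We take $L$ {\it short} types of energy $1$ and $L$ {\it long} types of energy $\sqrt L$.

\begin{algorithm}
~
\begin{enumerate}
\item {\it Specification}: Form
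\begin{equation}
{\bf W}=\left[\begin{array}{rc}
{\bf P}_m\otimes{\bf Q}_{m+1}&{\bf F}_m\otimes{\bf I}_{m+1}\\
-{\bf Q}_m\otimes{\bf P}_{m+1}&{\bf I}_m\otimes{\bf F}_{m+1}
\end{array}\right].
\label{W}
\end{equation}
The left columns correspond to the short types. The right columns correspond to the long types $(u,v)$, where $0\le u<m$ and $0\le v\le m$. The {\it slot} of $(u,v)$ is $u+v$.

\item {\it Arrangement}: Turn each row into a word whose phases are the nonzero entries of the row. First write its long letters with slots less than $m$, by increasing slot. Then write all short letters in column order. Finally write its remaining long letters, by increasing slot.

\item {\it Connection}: Assign the $L$ upper words to the short types. Partition the $L$ lower words into cells of size $m$, connect each cell by ${\bf F}_m$, and assign the results to the long types.
\end{enumerate}
\end{algorithm}

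\begin{theorem}
Algorithm 1 produces a self-similar CCC with expansion $\theta_m=L+m\sqrt L$. It is an $({\bf e},\ellb)$-CCC whenever $\ellb$ is constant on the short types and constant on the long types, and its type matrix preserves this class of vectors. In particular, ${\bf 1}$ is admissible.
\end{theorem}

The proof is in Appendix III.

\subsection{Enlargement of the field}
Let $K=\mathbb Q(\sqrt{D_1},\dots,\sqrt{D_h})$ have degree $2^h$, where $h\ge1$ and the $D_j$ are positive integers.

\begin{algorithm}
~
\begin{enumerate}
\item {\it Specification}: For each $j$, solve Pell's equation $x^2-4D_jy^2=1$ in positive integers and put $m_j=(x-1)/2$. Then $m_j(m_j+1)=D_jy^2$. Let $\mathcal S_j$ be the output of Algorithm 1 for $m_j$.

\item {\it Composition}: Take as types the tuples $(i_1,\dots,i_h)$ of types of $\mathcal S_1,\dots,\mathcal S_h$, with the product of their energies. Let $\mathcal S_j$ act on the $j$th coordinate, leaving the others fixed, and compose these $h$ families.

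\item {\it Connection}: Call two tuples {\it alike} if they are short in the same coordinates. Partition the types into pairs of alike tuples and connect the two words of each pair by ${\bf F}_2$.
\end{enumerate}
\end{algorithm}

\begin{theorem}
For every real quadratic or multiquadratic field $K$, there is a primitive substitution whose expansion generates $K$, whose shift and self-similar flow have Lebesgue components, and whose self-similar flow is weakly mixing.
\end{theorem}

\begin{IEEEproof}
The pairing in Algorithm 2 exists because $m_1(m_1+1)$ is even. Let $\Lambda$ be the set of length vectors that agree on alike tuples. It contains ${\bf e}$ and ${\bf 1}$. By Theorem 3 and Example 1, each of the $h+1$ composed families is an $({\bf e},\ellb)$-CCC for all $\ellb\in\Lambda$. Its type matrix preserves $\Lambda$ and has ${\bf e}$ as an eigenvector. The composition inherits these properties. Its type matrix dominates the Kronecker product of the type matrices of the $\mathcal S_j$, so it is primitive.

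We have thus obtained a self-similar CCC for which ${\bf 1}$ is admissible, with expansion $\theta=2\prod_j\theta_{m_j}$. Apply Theorem 1. The conjugate of $\theta_m$ is
\[
\theta_m'=\frac{m\sqrt{m+1}}{\sqrt{m+1}+\sqrt m}\in\left(\tfrac12,\theta_m\right).
\]
Every nontrivial automorphism of $K$ therefore decreases $\theta^\rho$, so $\mathbb Q(\theta^\rho)=K$. The automorphism that changes the sign of $\sqrt{D_1}$ alone sends $\theta^\rho$ to a number greater than one. Hence $\theta^\rho$ is not a Pisot number, and (R1) applies.
\end{IEEEproof}

\section{Odd multiplicity}
A nonreal phase character and its conjugate contribute equally to the Lebesgue multiplicity. We therefore take $q=2$ and look for a self-similar CCC with an odd number of types. In this section, lengths and energies coincide and are integers.

\subsection{Patterns with gaps}
A {\it pattern} is a finite collection of nonoverlapping signed tiles at integer positions. A tile of length $\ell$ at position $t$ covers $t,\dots,t+\ell-1$. Unlike a word, a pattern may have gaps, but its row in a Fourier matrix is defined in the same way.

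\begin{example}
The circulant matrix ${\bf C}$ with first row $(-1,1,1,0,1,0,0)$ satisfies ${\bf CC}^H=4{\bf I}_7$. Place seven types of length two at $0,2,\dots,12$. Each row of ${\bf C}$ selects and signs four of them. We obtain seven patterns of energy eight whose cross-correlation sums vanish. They cover 8-element sets $S_1,\dots,S_7\subset\{0,\dots,13\}$. Let $\sigma(S)$ denote the sum of the elements of $S$. Each of the 14 points is covered four times, so
\begin{equation}
\sum_{p=1}^7\bigl(\sigma(S_p)-28\bigr)=4\cdot91-196=168\equiv0\pmod 8 .
\label{moment}
\end{equation}
\end{example}

Eight tiles of length one can be placed on any 8-element set and signed by the rows of ${\bf H}_8$. This gives eight patterns of the same shape. The next lemma, proved in Appendix IV, says that such groups of eight can fill the gaps in Example 3.

\begin{lemma}
There are 8-element sets of integers $U_1,\dots,U_\kappa$ such that an interval of integers is partitioned by one translate of each $S_p$ and eight translates of each $U_j$.
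\end{lemma}

\subsection{A generation algorithm}
Choose $r\ge4$ so large that $P=4^r/8\ge8\kappa+8$. For $0\le j<r$, take $P$ types of length $4^j$, called {\it class} $j$. Add the seven {\it special} types of length two from Example 3. The number of types is the odd integer $N=rP+7$.

\begin{algorithm}
~
\begin{enumerate}
\item {\it Partition}: Divide class $0$ into cells of eight types. Place the types of the $j$th cell on $U_j$ if $j\le\kappa$, and on $\{0,\dots,7\}$ otherwise. Sign each cell by the rows of ${\bf H}_8$. With the patterns of Example 3, this gives $P+7$ patterns of energy eight.

\item {\it Reservation}: Assign seven of the eight patterns of the last cell, which have no gaps, to the special types.

\item {\it Connection}: Translate the other $P$ patterns so that they partition $\{0,\dots,8P-1\}$. To do so, use Lemma 1 and append the remaining gapless patterns. Multiply the $P$ patterns by the entries of a row of ${\bf H}_P$ and superpose them. Assign the $P$ words obtained from the rows to class $r-1$.

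\item {\it Renaming}: For $j<r-1$, assign to the $u$th type of class $j$ the one-letter word consisting of the $u$th type of class $j+1$.
\end{enumerate}
\end{algorithm}

Every word is four times as long as its type. We convert the resulting substitution $\zeta$ to constant length by the standard device of cutting tiles into unit pieces \cite{Dekking}. For a letter $a$ of length $e$, put $\pi(a)=(a,0)(a,1)\cdots(a,e-1)$. Let $\eta(a,t)$ consist of the letters numbered $4t,\dots,4t+3$ in $\pi(\zeta(a))$, so that $\eta\circ\pi=\pi\circ\zeta$.

\begin{theorem}
Algorithm 3 produces a binary self-similar CCC with expansion four. The substitution $\eta$ is primitive and has constant length four, and its shift has a Lebesgue component of multiplicity exactly $N=2^{2r-3}r+7$.
\end{theorem}

The theorem, proved in Appendix V, answers the second question of the introduction.

\section{Family size, alphabet size, and expansion}
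\subsection{Family size}
Algorithm 1 uses $2m(m+1)$ types. Algorithm 3 gives one odd multiplicity for each sufficiently large $r$. We have not tried to minimize $\kappa$, and we do not know the smallest odd multiplicity of a substitution. By Theorem 2, the distinct lengths in Algorithm 3 cannot be dispensed with in a binary code, even though the final substitution $\eta$ has constant length.

\subsection{Alphabet size}
The phases in Algorithm 1 lie in $\Omega_q$ with $q=\mathrm{lcm}(8,2L)$. Since $\sqrt2\in\mathbb Q(\omega_q)$ only if $8$ divides $q$, Theorem 2 shows that Example 2 has the smallest possible phase group for its expansion.

\subsection{Expansion}
For $m=1,2,3,4$, Algorithm 1 gives the expansions
\[
2+\sqrt2,\qquad 6+2\sqrt6,\qquad 12+6\sqrt3,\qquad 20+8\sqrt5 .
\]
The first is a Pisot number and the others are not. Theorem 4 gives expansions of arbitrarily large algebraic degree. By Theorem 2, the expansion of a self-similar CCC generates a real abelian field, and we have realized those whose Galois group has exponent two. We leave open the other real abelian fields, as well as expansions that are algebraic units, such as the golden ratio.

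\section{Conclusion}
We have used CCCs with distinct lengths to construct two kinds of primitive substitutions with a Lebesgue component. The first kind has irrational expansion. It occurs in every real quadratic or multiquadratic field and includes examples with weakly mixing self-similar flows, which is impossible for integer expansion. The second kind has constant length four and a Lebesgue component of odd multiplicity.

\appendices
\renewcommand{\thesection}{\Roman{section}}
\section{Proof of Theorem 1}
Draw an arrow from each letter $a$ to each letter of $\zeta(a)$. Choose a strongly connected component that no arrow leaves. Let $\rho$ be its period and $\mathbb A$ one of its cyclic classes. Then $\zeta^\rho$ is primitive on $\mathbb A$, and all types occur in $\mathbb A$ because ${\bf M}$ is primitive. For any restriction with these two properties, the energies of the letters form a positive eigenvector with eigenvalue $\theta^\rho$. Hence the expansion is $\theta^\rho$, and the self-similar flow has tile lengths ${\bf e}$. Let $(X,T,\mu)$ be the shift of the restriction and $\bar e$ the mean energy of $x_0$.

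Fix an admissible $\ellb$. Let $t_u(x)$ be the position of $x_u$ when $x_0$ is at position zero, and define
\[
\gamma_{ij}(\tau)=\int_X\ \sum_{u:\,t_u(x)=\tau}f_i(x)\,[f_j(T^ux)]^\ast\,d\mu(x).
\]
We claim that
\begin{equation}
\gamma_{ij}(\tau)=0\quad\text{unless $i=j$ and $\tau=0$},\qquad \gamma_{ii}(0)>0 .
\label{white}
\end{equation}
The case $\tau=0$ is immediate, so let $\tau\ne0$.

By admissibility and the composition rule, the words $\zeta^n(p)$ form an $({\bf e},\ellb)$-CCC. With ${\bf D}=\diag({\bf e})$, their Fourier matrix satisfies ${\bf B}_n{\bf D}{\bf B}_n^H=\theta^n{\bf D}$. As ${\bf B}_n$ is square, this implies
\[
{\bf B}_n^H(\theta^n{\bf D})^{-1}{\bf B}_n={\bf D}^{-1}.
\]
Denote the sequences of $\zeta^n(p)$ by $s^{n,p}_i$. Comparing coefficients gives
\begin{equation}
\sum_p\frac{R_{s^{n,p}_i,\,s^{n,p}_j}(\tau)}{\theta^ne_p}=0 .
\label{column}
\end{equation}
The numerator does not change when the word is multiplied by a phase. We may therefore evaluate it on $\zeta^n(a)$, where $a\in\mathbb A$ has type $p$. Up to a bounded error from the ends, it is the sum along this word of a function of boundedly many consecutive letters, and the integral of that function is $\gamma_{ij}(\tau)$. The denominator is the sum of the energies along the same word. As $n\to\infty$ through multiples of $\rho$, each term of (\ref{column}) thus converges to $\gamma_{ij}(\tau)/\bar e$. This proves (\ref{white}).

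For $\ellb={\bf 1}$, (\ref{white}) is assertion 2). For assertion 1), take $\ellb={\bf e}$ and $\delta=\min_ie_i$. On the suspension, let $G_i(x,t)=f_i(x)$ for $0\le t<\delta$, and let $G_i=0$ elsewhere. The correlation of $G_i$ and $G_j$ at time $t$ is
\[
\frac1{\bar e}\sum_\tau\gamma_{ij}(\tau)\max(\delta-|t-\tau|,0).
\]
It vanishes for $i\neq j$. For $i=j$ it is a positive multiple of $\max(\delta-|t|,0)$, whose Fourier transform is integrable and positive almost everywhere. This gives the Lebesgue component. A periodic system has discrete spectrum, so the substitution is aperiodic.

\section{Proof of Theorem 2}
Taking determinants in (\ref{ccc}) gives $\theta^N=|\det{\bf B}(0)|^2\in\mathbb Q(\omega_q)$. A conjugate of $\theta$ over $\mathbb Q(\theta^N)$ is an eigenvalue of ${\bf M}$ with modulus $\theta$. It equals $\theta$ because ${\bf M}$ is primitive. Hence $\theta\in\mathbb Q(\theta^N)\subset\mathbb Q(\omega_q)$. For the listed values of $q$, the real algebraic integers of this field are rational integers. This proves 1).

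For 2), take ${\bf e}={\bf 1}$ and regard ${\bf B}$ as a matrix of integer polynomials in $z=\exp(2\pi\mathrm ik)$. In each row, each of the powers $z^0,\dots,z^{\theta-1}$ occurs exactly once, with coefficient $\pm1$. Since ${\bf B}(z){\bf B}(z^{-1})^T=\theta{\bf I}$, we have $\det{\bf B}(z)=cz^\nu$ with integers $c,\nu$ and $c^2=\theta^N$. Logarithmic differentiation gives
\[
\nu=\theta^{-1}\,\mathrm{tr}\left(z{\bf B}'(z){\bf B}(z^{-1})^T\right),
\]
and the constant term of the right side is $N(\theta-1)/2$.

Suppose that $N$ is odd. Then $\theta$ and $c$ are odd, so ${\bf B}$ is invertible over $\mathbb F_2[z,z^{-1}]$. However, ${\bf B1}\equiv(1+z+\dots+z^{\theta-1}){\bf 1}\pmod2$. This makes $1+z+\dots+z^{\theta-1}$ a unit of that ring, which contradicts $\theta>1$.

\section{Proof of Theorem 3}
Let ${\bf D}=\diag({\bf I}_L,\sqrt L\,{\bf I}_L)$. By (\ref{PQ}), the upper right block of ${\bf WDW}^H$ is
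\[
-({\bf P}_m{\bf Q}_m^H)\otimes({\bf Q}_{m+1}{\bf P}_{m+1}^H)+\sqrt L\,{\bf F}_m\otimes{\bf F}_{m+1}^H={\bf 0}.
\]
Computing the diagonal blocks in the same way, we obtain
\begin{equation}
{\bf WDW}^H=\diag\left(\bigl(L+m\sqrt L\bigr){\bf I}_L,\ \bigl(L+(m+1)\sqrt L\bigr){\bf I}_L\right).
\label{gram}
\end{equation}

Let the short and long types have lengths $\lambda$ and $\lambda'$. Give the $w$th short type, $0\le w<L$, the reference position $w\lambda$. Give a long type with slot $j$ the reference position $(j-m)\lambda'$ if $j<m$, and $L\lambda+(j-m)\lambda'$ if $j\ge m$.

An upper row of (\ref{W}) contains one long type in each of the slots $v,\dots,v+m-1$, for some $0\le v\le m$. A lower row contains one in each of the slots $u,\dots,u+m$, for some $0\le u<m$. In both cases the slots are consecutive, the first is at most $m$, and the last is at least $m-1$. Consequently the tiles of a row, placed at their reference positions, fill an interval in the order prescribed in step 2). The Fourier matrix after that step is therefore ${\bf W}$ multiplied on both sides by diagonal unitary matrices. By (\ref{gram}), these words form a CCC.

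All upper words have length $L\lambda+m\lambda'$ and energy $\theta_m$. All lower words have length $L\lambda+(m+1)\lambda'$ and a common energy, so Example 1 and the composition rule apply to step 3). After that step the lower words again have a common length, and their energy is
\[
m\bigl(L+(m+1)\sqrt L\bigr)=\sqrt L\,\theta_m .
\]
Hence ${\bf Me}=\theta_m{\bf e}$, and ${\bf M}$ preserves the stated class of length vectors. Finally, every word contains all short types, and every type occurs in the word of some short type. Thus ${\bf M}^2$ is positive.

\section{Proof of Lemma 1}
A {\it shape} is an 8-element set of integers up to translation. Take the free $\mathbb Z/8\mathbb Z$-module on the shapes, and impose the relation that the shapes in any partition of an interval into 8-element sets sum to zero. Write $[S]$ for the class of $S$ in the quotient. In particular, $[\{0,\dots,7\}]=0$.

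If $A\cup B$ and $A'\cup B'$ are partitions of the same 16-element set into 8-element sets, then
\[
[A]+[B]=[A']+[B'].
\]
Indeed, the rest of a long interval of length divisible by eight can be partitioned into 8-element sets, and the same sets complete both partitions.

Let $x\neq y$, and let $E$ be a 7-element set containing neither. The difference $[E\cup\{y\}]-[E\cup\{x\}]$ does not depend on $E$. For two disjoint choices of $E$ this is the preceding identity, and any two choices are disjoint from a common third one. By translation, the difference is a function $g(y-x)$, and we put $g(0)=0$. Choosing $E$ to avoid three given points shows that $g$ is additive. Any 8-element set is reached from $\{0,\dots,7\}$ by replacing one element at a time, so
\[
[S]=(\sigma(S)-28)\,g(1).
\]

By (\ref{moment}), $\sum_p[S_p]=0$. The formal sum of the seven shapes is therefore congruent modulo eight to a sum of relations, with multiplicities that we may take nonnegative. Place the corresponding partitioned intervals side by side. In the resulting partition, each shape occurs as often, modulo eight, as it does among $S_1,\dots,S_7$. The latter count is less than eight, so the excess is a nonnegative multiple of eight. The excess shapes give $U_1,\dots,U_\kappa$.

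\section{Proof of Theorem 5}
{\it The code.} The Fourier matrix of the $P+7$ patterns of step 1) is block diagonal. Its blocks are ${\bf H}_8$ and ${\bf C}$, each multiplied on the right by a diagonal unitary matrix. Its Gram matrix, weighted by the energies, is $8{\bf I}$. Step 3) multiplies $P$ of its rows by a diagonal unitary matrix and then by ${\bf H}_P$. Step 4) contributes an identity block on the other types. Hence (\ref{ccc}) holds with ${\bf Me}=4{\bf e}$.

A word of class $r-1$ contains every type of class $0$ and every special type, and a special word consists of types of class $0$. The graph of ${\bf M}$ is thus strongly connected and has cycles of lengths $r$ and $r+1$. So ${\bf M}$ is primitive.

{\it Primitivity.} Let $\zeta^\rho$ be primitive on $\mathbb A$, as in Theorem 1. It is also primitive on $-\mathbb A$, so these two sets are equal or disjoint. If they were disjoint, each $f_i$ would have constant sign on its support. The function $G_i$ of Appendix I would then have nonzero mean, which is impossible for an absolutely continuous spectral measure. Hence $\mathbb A$ contains all $2N$ letters, and $\zeta$ is primitive.

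The word $\eta^n(a,t)$ is a subword of length $4^n$ of $\pi(\zeta^n(a))$. Every letter occurs with bounded gaps in the words of a primitive substitution, so $\eta$ is primitive. From now on $(X,T,\mu)$ is the shift of $\eta$. It is the tower with heights ${\bf e}$ over the shift of $\zeta$, and is therefore aperiodic.

{\it Generators.} Let $E_n(a)$ be the image under $\eta^n$ of the cylinder $\{x_0=(a,0)\}$, and put
\[
g^\pm_{n,i}=1_{E_n(+i)}\pm1_{E_n(-i)} .
\]
By (R2), the sets $T^tE_n(a)$, with $a$ of type $i$ and $0\le t<4^ne_i$, partition $X$ for each $n$. An atom determines the letters in any fixed window about the origin, unless $t$ is within a bounded distance of an end of its range. The exceptional atoms have total measure $O(4^{-n})$. Hence the shifts of all the $g^\pm_{n,i}$ span a dense subspace of $L^2(X)$. Let $\mathcal H^+$ and $\mathcal H^-$ be the closed spans for the two signs.

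{\it The space $\mathcal H^-$.} By (\ref{white}) with $\ellb={\bf e}$, the functions $g^-_{0,i}\circ T^t$ are nonzero and mutually orthogonal. By (R2) and the definition of $\eta$,
\[
g^-_{n,i}=\sum_p\sum_t s^p_i(t)\;g^-_{n+1,p}\circ T^{-4^nt}.
\]
The matrix of this system is the transpose of ${\bf B}(z)$, with a power of the shift in place of $z$. By (\ref{ccc}), its inverse has Laurent polynomial entries. The functions of level $n+1$ are therefore combinations of shifts of the functions of level $n$. It follows that the $g^-_{0,i}\circ T^t$ form an orthogonal basis of $\mathcal H^-$. This space has Lebesgue spectrum of multiplicity $N$.

{\it The space $\mathcal H^+$.} We first show that ${\bf M}$ has no eigenvalue of modulus two. Let ${\bf My}=\lambda{\bf y}$ with ${\bf y}\ne{\bf 0}$ and $\lambda\neq0$. All words of class $r-1$ agree up to signs, and so do all special words. With step 4), this shows that ${\bf y}$ has a constant value $\lambda^ju$ on class $j$ and a constant value $v$ on the special types.

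A special word has eight letters of class $0$. A word of class $r-1$ has $8(P-7)=4^r-56$ letters of class $0$ and 28 special letters. Hence
\[
\lambda v=8u,\qquad \lambda^ru=(4^r-56)u+28v .
\]
Thus $u\neq0$ and $\lambda^{r+1}=(4^r-56)\lambda+224$. If $|\lambda|=2$, the right side has modulus at least $2\cdot4^r-336$, which exceeds $2^{r+1}$ for $r\ge4$. This is a contradiction.

Let $\bar\eta$ be the primitive substitution obtained from $\eta$ by erasing signs. Suppose that its matrix has an eigenvalue $\lambda$ with $|\lambda|=2$. Then there is a nonzero function $\phi$ on its letters whose sum over $\bar\eta^n(i,t)$ is $\lambda^n\phi(i,t)$. The vector $y_i=\sum_t\phi(i,t)$ satisfies ${\bf My}=\lambda{\bf y}$, so it is zero. But $\bar\eta^n(i,t)$ consists of whole tiles and at most two partial tiles. The sum of $\phi$ over this word is therefore bounded in $n$, a contradiction.

By (R3), the shift of $\bar\eta$ has singular spectrum; if it is periodic, this is trivial. The function $g^+_{0,i}$ is the indicator of a letter in this factor, so its spectral measure is singular. By (R2), the correlation of $g^+_{n,i}$ vanishes at times not divisible by $4^n$, and at time $4^nt$ it is $4^{-n}$ times the correlation of $g^+_{0,i}$ at time $t$. Its spectral measure is thus a multiple of the lift of a singular measure under $z\mapsto z^{4^n}$, and is singular.

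Hence $\mathcal H^+$ has singular spectrum. It is consequently orthogonal to $\mathcal H^-$, and $L^2(X)=\mathcal H^+\oplus\mathcal H^-$. The Lebesgue multiplicity is exactly $N$.

\end{document}
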